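# Filling of wedges in the planar Ising model: convex corners, re-entrant corners and other $M$-sector cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a boundary field fills a wedge in the low temperature Ising model. The wedge consists of $M$ sectors of square or triangular lattice, its opening angle $\Theta$ is any positive number, and its two sides may carry different positive fields. We prove that the Gibbs measure is unique if and only if $\Theta+\alpha+\tilde\alpha\le\pi$, where $\alpha,\tilde\alpha$ are explicit contact angles. This is the criterion predicted by capillarity theory. To our knowledge it had been derived from the lattice model only for the half-plane and the right-angled corner. In particular, a re-entrant corner is never filled. We also prove the predicted critical behaviour along the walls: the order parameter vanishes linearly and its profile is exponential. The proofs use a two-variable version of Elvey Price's method for counting walks in non-convex cones.

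## 1. Introduction

Below its critical temperature, the Ising model on a half-plane with a boundary field $h>0$ has a wetting transition. For small $h$ the minus phase can touch the wall, and there are several Gibbs measures. From a value $h_w$ computed by Abraham [1] onwards, a film of plus phase covers the wall and the Gibbs measure is unique [13].

This article concerns the same question in a wedge of opening $\Theta$. Capillarity theory [9, 15] predicts that the plus phase invades the wedge exactly when $\Theta+\alpha+\tilde\alpha\le\pi$, where $\alpha$ and $\tilde\alpha$ are the contact angles of the two sides. This is the *filling transition*. Effective interface models [18, 19] predict further that the transition is continuous. They give the droplet in the corner an exponentially distributed size, with mean inversely proportional to the distance from the threshold. The problem is to derive these predictions from the Ising model itself, for a general wedge.

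Our method comes from Elvey Price's enumeration of walks avoiding a quadrant [11]. The generating function of those walks does not converge on the kernel curve. He cuts the cone into quadrants, uses each piece on its own strip of the universal cover of the curve, and glues the pieces by analytic continuation.

We meet the same obstacle. Filling is governed by a two-variable series of correlations between the sides, at a point beyond the domain where this series is known to converge. We cut the wedge into sectors and glue in both variables at once. This produces a function satisfying
$$\Gamma(z,w)+\Gamma(w,z)=2\phi(z-w),$$
with $\phi$ explicit. The transition occurs when the point in question meets a pole of $\phi$.

### 1.1. Past research on Ising wedges

The right-angled corner of the square lattice with a boundary field was solved by Abraham and Maciołek [2], using transfer matrices. For other angles, the results known to us rest on thermodynamics [15], interface models [18, 19], or field theory near the critical point [10]; see the review [21]. Pfister and Velenik [20] studied the macroscopic shape of interfaces near a wall rigorously, using the duality that we use in Section 3.1.

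Several of our tools are standard. The order–disorder variables are those of Kadanoff and Ceva [16], and their linear relations are reviewed in [6]. The elliptic weights are Baxter's [3], and the discrete exponentials are those of [4, 5, 8]. Integrating a product of two solutions is an idea of Smirnov [22]. Boundary fields on a half-plane are treated with these variables in [7].

### 1.2. Main results

Fix a modulus $k\in(0,1)$ and let $k'=\sqrt{1-k^2}$. We rescale the argument of every Jacobi function by $2K/\pi$. The quarter periods are then $\pi/2$ and $i\beta/4$, where $\beta=2\pi K'/K$.

Fix $M\ge1$ and angles $\theta_0,\dots,\theta_M\in[0,\pi/2)$ with $0<\theta_{j-1}+\theta_j\le\pi/2$. Set
$$\omega_0=0,\qquad \omega_j=\omega_{j-1}+\theta_{j-1}+\theta_j,\qquad \Theta=\omega_M .$$
For $1\le j\le M$, *sector $j$* is a copy of $\mathbb N^2$ with three families of edges, each carrying an angle:

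- from $(p,q)$ to $(p+1,q)$, with angle $\theta_{j-1}$ and direction $\omega_{j-1}$;
- from $(p,q)$ to $(p,q+1)$, with angle $\theta_j$ and direction $\omega_j$;
- from $(p+1,q)$ to $(p,q+1)$, with angle $\pi/2-\theta_{j-1}-\theta_j$.

Its vertices $(n,0)$ form *ray $j-1$* and its vertices $(0,n)$ form *ray $j$*. The *wedge* is obtained by gluing consecutive sectors along their common ray. If an edge of angle $\theta_e$ is given length $2\cos\theta_e$, the wedge has opening $\Theta$. Its coupling $J_e$ is defined by
$$\sinh 2J_e=\operatorname{sc}\theta_e .$$

Every ferromagnetic triangular or square lattice below its critical temperature has this form [3, 5]. The triangular lattice corresponds to a 3-periodic sequence $\theta_j$ with $\theta_0+\theta_1+\theta_2=\pi/2$. The square lattice arises when the angle of each diagonal is $0$.

The *sides* are ray $0$, with vertices $v_n$, and ray $M$, with vertices $\tilde v_n$. We put a field $h>0$ on each $v_n$ and a field $\tilde h>0$ on each $\tilde v_n$, for $n\ge1$. The apex $v_0=\tilde v_0$ has any field $h_0\ge0$. We write $\theta=\theta_0$ and $\tilde\theta=\theta_M$. In general, a tilde marks the analogue of an object for the second side.

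Define $h_w$, and the *contact angle* $\alpha\in[0,\pi/2)$ for $h\le h_w$, by
$$\tanh h_w=k\operatorname{sn}\left(\tfrac\pi4-\tfrac\theta2\right)\operatorname{sn}\tfrac\pi4,\qquad \tanh h=k\operatorname{sn}\left(\tfrac\pi4-\tfrac\theta2\right)\operatorname{sn}\left(\tfrac\pi4-\tfrac\alpha2\right).\tag{1}$$
For $h>h_w$ set $\alpha=0$. Finally let
$$\delta=\Theta+\alpha+\tilde\alpha-\pi,\qquad \lambda(s)=k'\operatorname{nd}\tfrac{s+\theta}2\operatorname{nd}\tfrac{s-\theta}2 .$$

**Theorem 1.1.** *The Ising model on the wedge has a unique Gibbs measure if and only if $\delta\le0$.*

Let $\Delta(v)=\langle\sigma_v\rangle^+-\langle\sigma_v\rangle^-$ be the difference between the maximal and minimal Gibbs measures at the vertex $v$.

**Theorem 1.2.** *Fix the wedge, $k$ and $h_0$. Let $(h,\tilde h)$ vary in a compact subset of $(0,h_w)\times(0,\tilde h_w)$, with $\delta>0$ sufficiently small. Then, uniformly in $n\ge0$,*
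$$\Delta(v_n)=\Delta_\infty\left(1-e^{-n/\xi}\right)+O(\delta),\qquad \Delta_\infty=-\frac{d}{dh}\log\lambda(\alpha)>0,\qquad \frac1\xi=\log\frac{\lambda(\alpha)}{\lambda(\alpha-\delta)} .$$
*Moreover $\xi\asymp\delta^{-1}$, and $\Delta(v)\asymp\delta$ for every fixed vertex $v$.*

Thus $e^{-n/\xi}$ plays the role of the probability that the corner droplet covers $v_n$. The theorem describes the walls; we do not determine the limiting profile in the interior.

**Examples.** If $\theta=\tilde\theta$, $h=\tilde h$ and $\Theta\le\pi$, the wedge is filled exactly when
$$\tanh h\ \ge\ k\operatorname{sn}\left(\tfrac\pi4-\tfrac\theta2\right)\operatorname{sn}\tfrac\Theta4 .$$
For the right angle of the isotropic square lattice, the threshold is $\cosh2h=\cosh2J-e^{-2J}\sinh^22J$, the known filling line [2]. The values $\theta=\pi/6$ and $\Theta=\pi/3,\,2\pi/3$ give the two convex corners of the isotropic triangular lattice.

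If $\Theta>\pi$, uniqueness never holds. For instance, the three-quadrant cone of $\mathbb Z^2$, with plus spins on the missing quadrant, has several Gibbs measures at every subcritical temperature.

Section 2 collects facts about elliptic functions. Section 3 derives the functional equation, Theorem 3.6. Sections 4 and 5 prove Theorems 1.1 and 1.2. Two verifications of signs are left to Appendix A.

## 2. Parameterisation of the kernel curve

Define
$$\phi(z)=\operatorname{nc}\tfrac z2,\qquad \epsilon(z)=i\sqrt{k'}\operatorname{sc}\tfrac z2,\qquad x_\theta(z)=\epsilon(z+\theta)\,\epsilon(z-\theta).$$
The function $\phi$ is even, changes sign under translation by $2\pi$ or $i\beta$, and has simple poles at $\pi+2\pi\mathbb Z+i\beta\mathbb Z$. The function $\epsilon$ is odd and satisfies $\epsilon(z+\pi)=1/\epsilon(z)$. Hence $x_\theta$ is an even elliptic function of order 2, with periods $2\pi$ and $i\beta$, roots $\pm\theta$, and $x_\theta(z+\pi)=1/x_\theta(z)$.

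We write $X=x_\theta$ and $Y=x_{\tilde\theta}$ for the two sides. The first two lemmas hold for any $\theta\in[0,\pi/2)$.

**Lemma 2.1.** *We have $X(s+i\beta/2)=\lambda(s)$ and $\lambda(\pi-s)=1/\lambda(s)$. Moreover $\lambda'>0$ on $(0,\pi)$ and $\lambda'(\pi)=0$. If $|\Re z|<\pi/2$, then $|X(z)|\le\lambda(\Re z)<1$.*

*Proof.* The first identity follows from $\operatorname{sc}(u+i\beta/4)=i\operatorname{nd}u$, and the second from $X(\pi-z)=1/X(z)$. The critical points of $X$ are its half periods, and $\lambda(0)<1<\lambda(\pi)$. This gives the statements on $\lambda'$.

Let $z=s+it$, $p=\frac{s+\theta}2$, $q=\frac{s-\theta}2$ and $T=-\operatorname{sn}^2(it/2)\in[0,\infty]$. The addition formulae give
$$|X(z)|^2=\lambda(s)^2\,\frac{(T+\operatorname{sn}^2p)(T+\operatorname{sn}^2q)}{(T+\operatorname{cd}^2q)(T+\operatorname{cd}^2p)} .$$
If $|s|<\pi/2$ then $|p|+|q|<\pi/2$. Since $\operatorname{cd}u=\operatorname{sn}(\pi/2-u)$, the fraction is at most $1$. ∎

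**Lemma 2.2.** *With $X=X(z)$ in the first two lines,*
$$\phi(z-\theta)=\operatorname{nc}\theta\;\phi(z+\theta)-\operatorname{sc}\theta\;X\phi(z+\pi-\theta),\tag{2}$$
$$X\phi(z+\pi+\theta)=\operatorname{nc}\theta\;X\phi(z+\pi-\theta)-\operatorname{sc}\theta\;\phi(z+\theta),\tag{3}$$
$$\phi(z-\theta)\phi(w-\theta)-X(z)X(w)\,\phi(z+\pi+\theta)\phi(w+\pi+\theta)=\big(1-X(z)X(w)\big)\phi(z-w).\tag{4}$$

*Proof.* We use the classical identity $\operatorname{cn}(a-b)=\operatorname{cn}a\operatorname{cn}b+\operatorname{sn}a\operatorname{sn}b\operatorname{dn}(a-b)$. Since $X\phi(z+\pi-\theta)=\operatorname{sc}\frac{z+\theta}2\operatorname{dc}\frac{z-\theta}2$, the case $(a,b)=(\frac{z+\theta}2,\theta)$ is (2). Combining (2) at $z$ and at $z+\pi$ gives (3).

The same identity can be written
$$\phi(a)\phi(b)=\phi(a-b)-\tfrac1{k'}\,\epsilon(a)\epsilon(b)\operatorname{dc}\tfrac{a-b}2 .$$
Apply this to both products in (4), and use $X(z)\epsilon(z+\pi+\theta)=\epsilon(z-\theta)$. ∎

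The field enters through the following functions. Let $C=\cosh2h$, $S=\sinh2h$ and
$$\phi_1(z)=\phi(z+\theta),\qquad \phi_2(z)=\phi(z+\pi-\theta),$$
$$N=C\phi_1-\phi_2,\qquad \rho=(X-C)\phi_1+(1-CX)\phi_2 .$$
Put $s_0=\pi-\alpha$ and $z_0=s_0+i\beta/2$.

**Lemma 2.3.**

1. *We have $\rho(s+i\beta/2)\ne0$ for $\alpha<s<s_0$.*
2. *If $h\le h_w$, then $z_0$ is a simple root of $\rho$, and $N(z_0)\neq0$.*
3. *If $h>h_w$, then $\rho(z_0)\ne0$ and $(N/\rho)'(z_0)\ne0$.*
4. *If $h<h_w$, then $z_0$ is the only root of $\rho$, modulo $i\beta$, with $\pi/2\le\Re z<\pi$. If $\theta>0$, then $\rho$ has a double pole at $\pi-\theta$.*

*Proof.* Let $z=s+i\beta/2$, $A=\frac\pi4+\frac\theta2$ and $r=\frac s2-\frac\pi4$. Then
$$\phi_1=ik\operatorname{sd}(A+r),\qquad \phi_2=ik\operatorname{sd}(A-r),\qquad X=\frac{\operatorname{dn}(A-r)}{\operatorname{dn}(A+r)} .$$
By the addition formulae, $\phi_1+\phi_2\ne0$ for $|r|<\pi/2$, and
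$$\frac{X-1}{X+1}=k^2\frac{\operatorname{sn}A\operatorname{cn}A}{\operatorname{dn}A}\cdot\frac{\operatorname{sn}r\operatorname{cn}r}{\operatorname{dn}r},\qquad \frac{\phi_1-\phi_2}{\phi_1+\phi_2}=\frac{\operatorname{cn}A}{\operatorname{sn}A\operatorname{dn}A}\cdot\frac{\operatorname{sn}r}{\operatorname{cd}r}.\tag{5}$$
We also have $\rho=\cosh^2h\,(X-1)(\phi_1-\phi_2)-\sinh^2h\,(X+1)(\phi_1+\phi_2)$. Therefore
$$\rho=\cosh^2h\,(X+1)(\phi_1+\phi_2)\left(k^2\operatorname{cd}^2A\operatorname{sn}^2r-\tanh^2h\right).$$
Comparing with (1) gives the statements about $\rho$ in (1)–(3) of the lemma.

If $N=\rho=0$ at $z_0$, then $\phi_2=C\phi_1$ and $\phi_1=C\phi_2$. This forces $\phi_1+\phi_2=0$, which is false.

If $h>h_w$ then $X'(z_0)=0$, so at $z_0$
$$(N/\rho)'=X(1-C^2)(\phi_1'\phi_2-\phi_1\phi_2')/\rho^2 .$$
This is non-zero, because the second ratio in (5) has positive derivative in $r$.

Modulo $2\pi$ and $i\beta$, the poles of $\rho$ are among $\theta$, $\pi+\theta$ and $\pi-\theta$. The last is double because of the term $X\phi_1$, and the total order is at most 4. For $h<h_w$ we know four roots:

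- $z_0$ and $\alpha+i\beta/2$;
- $-\pi/2$, where $X=-1$ and $\phi_1=\phi_2$;
- $-\pi/2+i\beta/2$, where $X=1$ and $\phi_1=-\phi_2$.

So there are no others. ∎

## 3. Functional equations for the wedge

### 3.1. Reduction to boundary correlations

We start with two known consequences of correlation inequalities.

**Lemma 3.1.** *The Gibbs measure is unique if and only if $\Delta$ vanishes identically. For any two vertices, $\Delta(u)\ge c\Delta(v)\geq 0$, with $c>0$ locally uniform in the fields. Moreover $\Delta(v)$ is non-increasing in $h$ and $\tilde h$.*

*Proof.* The first statement is a standard consequence of the FKG inequality [12]. In any Gibbs measure, $\sigma_u$ has the same mean as $\tanh(h_u+\sum_vJ_{uv}\sigma_v)$, where $h_u$ is the field at $u$. A monotone coupling of the two extreme measures therefore gives the second statement when $J_{uv}>0$. Such edges connect the wedge.

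For the last statement we follow [13]. Take independent finite-volume configurations $\sigma$ and $\sigma^*$ with plus and minus boundary conditions. Since all fields are non-negative, Lebowitz's inequality [17] states that $\operatorname{Cov}(\sigma_u-\sigma_u^*,\,\sigma_v+\sigma_v^*)\le0$. This covariance is the derivative of the mean of $\sigma_u-\sigma^*_u$ with respect to $h_v$. ∎

From now on $\langle\cdot\rangle$ denotes the maximal Gibbs measure. We represent the fields by a ghost vertex $\mathfrak g$ with spin $+1$, joined by a *spoke* to each vertex on the sides. This creates *outer faces* $f_n$, bordering the edge $v_nv_{n+1}$, and $\tilde f_n$, bordering $\tilde v_n\tilde v_{n+1}$. For a finite set $\gamma$ of edges and spokes, put
$$\mu_\gamma=\prod_{uv\in\gamma}e^{-2J_{uv}\sigma_u\sigma_v}.$$
For outer faces $f$ and $f^*$, let $G(f,f^*)=\langle\mu_\gamma\rangle$, where $\gamma$ is the set of spokes between them.

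**Lemma 3.2.** *We have $0<G\le1$ and $G(f,f^{**})\ge G(f,f^*)G(f^*,f^{**})$. For $n\ge1$, the ratio*
$$R(a,b)=\frac{G(f_a,f_n)G(f_{n-1},\tilde f_b)-G(f_a,f_{n-1})G(f_n,\tilde f_b)}{G(f_a,\tilde f_b)}$$
*is monotone in $a>n$ and in $b$, and tends to $S\Delta(v_n)$ as $a,b\to\infty$.*

*Proof.* Identify all vertices far from the apex with the ghost. The resulting graph is planar. By Kramers–Wannier duality, $G$ is the two-point function of a ferromagnet on its dual, so the inequalities are those of Griffiths.

The outer faces lie on one face of the dual graph. Hence the four-point function of four of them, taken in order, equals $G_{12}G_{34}-G_{13}G_{24}+G_{14}G_{23}$ [14]. These facts persist in the infinite-volume limit.

Apply the last formula to $f_a,f_n,f_{n-1},\tilde f_b$, and let $\gamma$ be the set of spokes between $f_a$ and $\tilde f_b$. The four-point function is $\langle\mu_\gamma(C+S\sigma_{v_n})\rangle$, and $G_{23}=C-S\langle\sigma_{v_n}\rangle$. So
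$$R(a,b)=S\left(\langle\sigma_{v_n}\rangle+\frac{\langle\sigma_{v_n}\mu_\gamma\rangle}{\langle\mu_\gamma\rangle}\right).$$
Reverse all spins. The last fraction becomes minus the mean of $\sigma_{v_n}$ in the minimal Gibbs measure for modified fields, namely the true fields on $\gamma$ and their opposites elsewhere.

By FKG, these measures increase with $a$ and $b$, and lie below $\langle\cdot\rangle^-$. Their limit is a Gibbs measure for the true fields, so it equals $\langle\cdot\rangle^-$. ∎

### 3.2. Linear relations

The *level* of a vertex $(p,q)$ is $p+q$. Edges joining two levels are called *radial*. The faces between levels $n$ and $n+1$ form a chain from $f_n$ to $\tilde f_n$, which we call *chain $n$*.

For a face $f$ in chain $n$, the *string* $\gamma(f)$ consists of the spokes at $v_1,\dots,v_n$ and the radial edges crossed in following the chain from $f_n$ to $f$.

A *corner* is an incident pair (vertex, face). Let $O_n$ list the corners of chain $n$ at level $n$, from $f_n$ to $\tilde f_n$. Let $I_{n+1}$ list its corners at level $n+1$, from $\tilde f_n$ back to $f_n$. We order all corners by
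$$O_0\prec(\mathfrak g,\tilde f_0)\prec I_1\prec O_1\prec(\mathfrak g,\tilde f_1)\prec I_2\prec\cdots\quad\cdots\prec(\mathfrak g,f_2)\prec(\mathfrak g,f_1)\prec(\mathfrak g,f_0).$$
For corners $c=(u,f)\prec d=(u^*,f^*)$, define
$$\Phi(c,d)=-\Phi(d,c)=\left\langle\sigma_u\sigma_{u^*}\,\mu_{\gamma(f)\triangle\gamma(f^*)}\right\rangle .$$

We never use the spoke at the apex. Each other edge or spoke $uv$, with faces $f^-$ and $f^+$, has one of two types.

- *Type 1:* radial edges and the spokes at the $v_n$. We name the faces so that $\gamma(f^+)=\gamma(f^-)\cup\{uv\}$, and set $\varepsilon=1$. Two of the four corners are *partners* if they share a vertex.
- *Type 2:* edges within a level and the spokes at the $\tilde v_n$. Here $u$ is the endpoint nearer to ray $0$, or $u=\tilde v_n$ for a spoke. The face $f^-$ is the one in the lower chain, and $\varepsilon=-1$. Two corners are *partners* if they share a face.

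A function $F$ on corners *propagates* at $uv$ if, with $J=J_{uv}$,
$$\begin{aligned}\varepsilon F(u,f^+)&=\cosh2J\;F(u,f^-)-\sinh2J\;F(v,f^-),\\ F(v,f^+)&=\cosh2J\;F(v,f^-)-\sinh2J\;F(u,f^-).\end{aligned}\tag{6}$$

**Lemma 3.3.** *We have $|\Phi|\le1$. For each corner $d$, the function $\Phi(\cdot,d)$ propagates at every edge and spoke of type 1 or 2. If $d$ is one of the four corners involved, $\Phi(d,d)$ is to be read as $+1$ if the partner of $d$ precedes it, and $-1$ otherwise.*

Next we define explicit solutions. Consider a radial edge directed outwards from $u$ to $v$, with direction $\omega$ and angle $\vartheta$. Set
$$\arg(u,f^\mp)=\omega\mp\vartheta,\qquad \arg(v,f^\mp)=\omega-\pi\pm\vartheta .$$
Let $X_j(z)=x_{\theta_j}(z-\omega_j)$. For a corner $c$ at the vertex $(p,q)$ of sector $j$, let
$$e_z(c)=X_{j-1}(z)^pX_j(z)^q\,\phi(z-\arg c).$$

**Lemma 3.4.** *The function $e_z$ is well defined and propagates at every edge of the wedge.*

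Both lemmas are proved in Appendix A.

### 3.3. Analytic reformulation

Let
$$\Omega_j=\{z:|\Re z-\omega_j|<\pi/2\},\qquad \Omega=\bigcup_{j=0}^M\Omega_j=\{z:-\pi/2<\Re z<\Theta+\pi/2\}.$$
By Lemma 2.1, $|X_j|<1$ on $\Omega_j$.

Let $p_j^\pm$ be the path from the apex to infinity that alternates between the vertices of ray $j$ and the faces $f^\pm$ of its edges. Each step of this path is a corner $c$. Put $\eta(c)=1$ if the step goes from a vertex to a face, and $\eta(c)=-1$ otherwise. We write $\int_pF=\sum_{c\in p}\eta(c)F(c)$.

**Lemma 3.5.** *Let $|F|\le1$. Then $\int_{p_j^\pm}Fe_z$ is holomorphic for $z\in\Omega_j$, with locally uniform bounds independent of $F$. Two of these integrals agree on their common domain if $F$ propagates at all edges between the two paths.*

*Proof.* The series is dominated by a geometric series in $X_j$. The only poles in $\Omega_j$ of the factors $\phi$ occur at the outer ends of edges, and are cancelled by the roots of $X_j$.

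If $F$ and $e_z$ both satisfy (6), then
$$(Fe_z)(u,f^-)-(Fe_z)(v,f^-)=(Fe_z)(u,f^+)-(Fe_z)(v,f^+).$$
So a path may be moved across the edge $uv$. Summing along ray $j$ compares $p_j^-$ with $p_j^+$.

Summing over sector $j$ up to level $n$ compares $p_{j-1}^+$ with $p_j^-$. The error consists of $O(n)$ terms near level $n$. For $z\in\Omega_{j-1}\cap\Omega_j$ away from the poles of $\phi$, these terms are exponentially small. ∎

For $i\le j$ and $(z,w)\in\Omega_i\times\Omega_j$, define
$$\Gamma(z,w)=\sum_{c\in p_i^-}\ \sum_{d\in p_j^+}\eta(c)\eta(d)\,\Phi(c,d)\,e_z(c)e_w(d).$$

**Theorem 3.6.** *These series glue to a meromorphic function on $\Omega\times\Omega$ which satisfies*
$$\Gamma(z,w)+\Gamma(w,z)=2\phi(z-w).\tag{7}$$
*It is holomorphic near $\{\Re z\le\Re w\}$, with locally uniform bounds independent of the fields. Hence its only poles lie along $z-w\in\{\pi,3\pi,\dots\}+i\beta\mathbb Z$, where $\Gamma-2\phi(z-w)$ is holomorphic.*

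*Proof.* As long as $i\le j$, changing $i$ moves the first path only across edges that have no corner on $p_j^+$. The same holds for $j$, by antisymmetry of $\Phi$. The indices $i$ with $z\in\Omega_i$ form an interval. So by Lemmas 3.3 and 3.5, the series glue to a holomorphic function on $\bigcup_{i\le j}\Omega_i\times\Omega_j$. This open set contains every point of $\Omega\times\Omega$ with $\Re z\le\Re w$.

Now let $z,w\in\Omega_j$. For each fixed $d\in p_j^+$, move the first path across ray $j$ to $p_j^+$. By Lemma 3.3, the diagonal value to be used is $\Phi(d,d)=\eta(d)$. Therefore
$$\Gamma(z,w)=\sum_{\substack{c,d\in p_j^+\\ c\ne d}}\eta(c)\eta(d)\Phi(c,d)e_z(c)e_w(d)+\int_{p_j^+}e_ze_w .$$
The first term is antisymmetric in $z$ and $w$. By (4), the second telescopes to $\phi(z-w)$. This proves (7) near $\{\Re z=\Re w\}$, and (7) then extends $\Gamma$ to the rest of $\Omega\times\Omega$. ∎

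We now relate these functions to $G$. We call a pole *fixed* if it is an at most simple pole at a pole of $\phi_1$ or $\phi_2$ in the variable $z$, or of $\tilde\phi_1$ or $\tilde\phi_2$ in the variable $w$. Fixed poles are real modulo $i\beta$.

**Proposition 3.7.** *For each outer face $f\ne f_0$ there is a meromorphic function $U_f$ on $\Omega$, with only fixed poles, such that for $z\in\Omega_0$*
$$\rho(z)\sum_{a\ge0}G(f_a,\tilde f_b)X(z)^a=U_{\tilde f_b}(z),\tag{8}$$
$$\rho(z)\Big(\sum_{a\ge b}-\sum_{a<b}\Big)G(f_a,f_b)X(z)^a=U_{f_b}(z)-2N(z)X(z)^b\qquad(b\ge1).\tag{9}$$
*Moreover the function*
$$H(z,w)=\rho(z)\tilde\rho(w)\sum_{a,b\ge0}G(f_a,\tilde f_b)X(z)^aY(w)^b$$
*extends from $\Omega_0\times\Omega_0$ to $\Omega\times\Omega$, and $H(z,w)-S\tilde S\,\Gamma(z,\Theta-w)$ has only fixed poles. Away from these poles, this difference and the $U_f$ are locally bounded, uniformly in $f$ and locally uniformly in the fields.*

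*Proof.* Let $F$ be bounded and propagate at the spokes of $v_1,v_2,\dots$. Write $g_n=F(\mathfrak g,f_n)$. Then (6) gives
$$S\,F(v_n,f_n)=g_{n-1}-Cg_n,\qquad S\,F(v_n,f_{n-1})=Cg_{n-1}-g_n .$$
The corresponding values of $e_z$ are $X^n\phi_1$ and $X^n\phi_2$. Summing, we find for $z\in\Omega_0$
$$\Lambda_zF:=S\int_{p_0^-}Fe_z-S\,F(v_0,f_0)\,\phi_1(z)-g_0N(z)=\rho(z)\sum_{n\ge0}g_nX(z)^n .$$

On the second side, the spoke relations take the same form after changing the sign of $F(\tilde v_n,\tilde f_n)$. The values of $e_{\Theta-w}$ there are $Y^n\tilde\phi_1(w)$ and $-Y^n\tilde\phi_2(w)$. So for $w\in\Omega_0$
$$\tilde\Lambda_wF:=-\tilde S\int_{p_M^+}Fe_{\Theta-w}+\tilde S\,F(v_0,\tilde f_0)\,\tilde\phi_1(w)-F(\mathfrak g,\tilde f_0)\tilde N(w)=\tilde\rho(w)\sum_{n\ge0}F(\mathfrak g,\tilde f_n)Y(w)^n .$$

Take $F=\Phi(\cdot,(\mathfrak g,f))$. It propagates at all edges of the wedge, so Lemma 3.5 extends $\Lambda_zF$ to $\Omega$.

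If $f=\tilde f_b$, reversing the spins of levels $0,\dots,b$ shows that $g_a=-G(f_a,\tilde f_b)$. This gives (8), with $U_f=-\Lambda_zF$.

If $f=f_b$, then $g_a=G(f_a,f_b)$ for $a>b$ and $g_a=-G(f_a,f_b)$ for $a<b$. The diagonal value is $+1$ at the spoke of $v_{b+1}$ and $-1$ at the spoke of $v_b$. Taking $g_b=1$ therefore leaves an extra term $2NX^b$. This gives (9), with $U_f=\Lambda_zF$.

Finally, apply $\Lambda_z$ to the first argument of $\Phi$ and $\tilde\Lambda_w$ to the second. The result is $-H(z,w)$. The double integral contributes $S\tilde S\,\Gamma(z,\Theta-w)$ to $H$. In every other term, the first argument is frozen at a corner of $f_0$, or the second at a corner of $\tilde f_0$. Such a corner is never met when the remaining path is moved, so Lemma 3.5 extends these terms with only fixed poles. ∎

The model is symmetric in its two sides, so the mirror images of (8) and (9) also hold.

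## 4. Nature of the set of Gibbs measures

Until the last step of this section we assume $\delta\ge0$. Then
$$s_0\le\Theta+\tilde\alpha<\Theta+\pi/2,$$
so $z_0\in\Omega$. Similarly $w_0=\pi-\tilde\alpha+i\beta/2\in\Omega$. These points lie outside $\Omega_0$, which is why the gluing is needed.

Let $\nu=2$ if $h\le h_w$, and $\nu=0$ otherwise. For a sequence $g=(g_a)$, define
$$\mathcal L(g)=\lim_{s\uparrow s_0}\,(s_0-s)^\nu\frac{d}{ds}\sum_{a\ge0}g_a\lambda(s)^a,$$
whenever the series converges for $\pi/2\le s<s_0$ and the limit exists. We use two properties of $\mathcal L$.

First, in every case $(s_0-s)^\nu\lambda'(s)$ is positive and tends to $0$. So $\mathcal L$ is monotone and ignores any finite number of terms. Consequently, if $g_a>0$ and $g^*_a/g_a\to L$, then
$$\mathcal L(g^*)=L\,\mathcal L(g)\ \text{ if }\mathcal L(g)<\infty,\qquad \mathcal L(g^*)=\infty\ \text{ if }\mathcal L(g)=\infty\text{ and }L>0.\tag{10}$$

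Second, suppose that $g$ is bounded and eventually non-negative, and that $\sum g_aX(z)^a=F(z)/\rho(z)$ on $\Omega_0$. Suppose that $F$ continues analytically along the line $\Im z=\beta/2$ for $\Re z<s_0$. By Lemmas 2.1 and 2.3 and Pringsheim's theorem, the series converges, and the identity holds, on this line for $\pi/2\le\Re z<s_0$. If $F$ is also holomorphic at $z_0$, then
$$\mathcal L(g)=-\frac{F(z_0)}{\rho'(z_0)}\ \text{ if }\nu=2,\qquad \mathcal L(g)=\Big(\frac F\rho\Big)'(z_0)\ \text{ if }\nu=0.\tag{11}$$
If instead $F$ has a pole at $z_0$, then $F/\rho$ has a pole of order greater than $\nu/2$, and $\mathcal L(g)=\infty$.

Define $\psi(f)=\mathcal L\big(G(f_a,f)\big)_a$ for $f\neq f_0$, and symmetrically $\tilde\psi(f)=\tilde{\mathcal L}\big(G(f,\tilde f_b)\big)_b$.

**Lemma 4.1.** *We have $0<\psi(f)<\infty$. The sequence $\psi(\tilde f_b)$ is bounded, while*
$$\psi(f_b)=c_0\,\lambda(\alpha)^{-b}+O(1)$$
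*for some $c_0>0$. If $h\le h_w$, then $c_0=2N(z_0)/\rho'(z_0)$.*

*Proof.* Apply (11) to (8) and (9). The functions $U_f$ contribute bounded terms. Since $X(z_0)=1/\lambda(\alpha)$, and $X'(z_0)=0$ when $\nu=0$, the last term of (9) contributes $c_0\lambda(\alpha)^{-b}$. By Lemma 2.3, $c_0\ne0$.

As $\psi\ge0$ and $\lambda(\alpha)<1$, we get $c_0>0$. Finally, Lemma 3.2 gives $\psi(f)\ge\psi(f_b)G(f_b,f)$, which is positive for large $b$. ∎

**Lemma 4.2.** *For $z\in\Omega_0$ we have*
$$\sum_{a\ge0}\tilde\psi(f_a)X(z)^a=F(z)/\rho(z),$$
*where $F$ is meromorphic on $\Omega$. Apart from fixed poles, its only pole with $\Re z<s_0+\delta+2\pi$ is $z_0+\delta$, modulo $i\beta$, provided that this point lies in $\Omega$. If $\tilde h\le\tilde h_w$, then $F(z)=-H(z,w_0)/\tilde\rho'(w_0)$.*

*Proof.* By the mirror image of (8), $H(z,w)=\rho(z)\sum_a\tilde U_{f_a}(w)X(z)^a$ for $z\in\Omega_0$. The series converges uniformly for $w$ near $w_0$, so we may apply the mirror image of (11) term by term. This shows that $F(z)$ is $-H(z,w_0)/\tilde\rho'(w_0)$ if $\tilde h\le\tilde h_w$, and $\partial_w(H/\tilde\rho)(z,w_0)$ otherwise.

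By Theorem 3.6 and Proposition 3.7, the first pole of $H$ that is not fixed is that of $2S\tilde S\,\phi(z+w-\Theta)$ at $z+w-\Theta=\pi$. For $w=w_0$ it lies at $z_0+\delta$ modulo $i\beta$. It gives $F$ a simple pole in the first case and a double pole in the second. ∎

*Proof of Theorem 1.1.* Let $Z=\mathcal L\big(\tilde\psi(f_a)\big)_a$. By Lemma 4.2, $Z$ is finite if $\delta>0$ and infinite if $\delta=0$.

Fix $n\ge2$. Multiply the ratio in Lemma 3.2 by its denominator and apply $\tilde{\mathcal L}$ in the variable $b$. By (10),
$$R(a,\infty)\,\tilde\psi(f_a)=G(f_a,f_n)\,\tilde\psi(f_{n-1})-G(f_a,f_{n-1})\,\tilde\psi(f_n).$$
As $a\to\infty$, we have $R(a,\infty)\to S\Delta(v_n)$. Now apply $\mathcal L$ in the variable $a$. The right-hand side gives the finite number
$$W_n=\psi(f_n)\tilde\psi(f_{n-1})-\psi(f_{n-1})\tilde\psi(f_n).$$

**Case 1: $\delta=0$.** Here $Z=\infty$, so (10) forces $\Delta(v_n)=0$. By Lemma 3.1, the Gibbs measure is unique.

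**Case 2: $\delta>0$.** Here (10) gives
$$S\,\Delta(v_n)\,Z=W_n .\tag{12}$$
If $W_n$ vanished for all $n\ge2$, the positive sequences $\psi(f_n)$ and $\tilde\psi(f_n)$ would be proportional. But by Lemma 4.1 and its mirror image, the first is unbounded and the second is bounded. So $\Delta(v_n)\ne0$ for some $n$.

**Case 3: $\delta<0$.** The quantity $\delta$ is continuous in the fields, and tends to $\Theta>0$ as $h,\tilde h\to0$. So there are smaller positive fields with $\delta=0$. For these $\Delta$ vanishes by Case 1. By Lemma 3.1, it also vanishes for the original fields. ∎

## 5. Behaviour near the filling transition

*Proof of Theorem 1.2.* All estimates below are uniform in the fields, by the bounds in Theorem 3.6 and Proposition 3.7. Here $\nu=2$ on both sides. Put
$$\lambda_0=\lambda(\alpha),\qquad\lambda_1=\lambda(\alpha-\delta),\qquad\kappa=\lambda'(s_0)/\lambda(s_0).$$
Then $\lambda_1/\lambda_0=e^{-1/\xi}$, and $1/\xi\asymp\delta$ by Lemma 2.1.

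Fix $\zeta>0$ such that $s_0+2\zeta<\min(\pi,\Theta+\pi/2)$ for all fields considered, and assume $\delta<\zeta/2$. Consider the strip $\pi/2\le\Re z\le s_0+\zeta$, modulo $i\beta$. By Lemmas 2.3 and 4.2, the only poles of $F/\rho$ in this strip are $z_0$ and $z_0+\delta$. Indeed, the fixed pole at $\pi-\theta$ is absorbed by the double pole of $\rho$.

Near $z_0$ we have
$$F(z)=\frac{r}{z-z_0-\delta}+O(1),\qquad |r|\asymp1 .$$
So the two residues of $F/\rho$ have size $\asymp\delta^{-1}$, and their ratio is $-1+O(\delta)$.

The function $X$ maps one period of the line $\Re z=\pi/2$ bijectively onto the unit circle. Write Cauchy's formula for $\tilde\psi(f_n)$ as an integral of $(F/\rho)\,X^{-n-1}X'$ along this line, and move the line to $\Re z=s_0+\zeta$. For $n\ge1$, the factor $X^{-n-1}X'$ has no pole in the strip. On the new line $|X|\ge\lambda(s_0+\zeta)$, by Lemma 2.1 and the identity $X(\pi-z)=1/X(z)$. Hence, for some $q<1$,
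$$\tilde\psi(f_n)=Z_0\lambda_0^n+Z_1\lambda_1^n+O(q^n\lambda_0^n),\qquad |Z_0|\asymp\delta^{-1},\qquad Z_1=-Z_0\,(1+O(\delta)).$$
It follows that $Z=Z_0/\kappa$. Writing $g_n=1-e^{-n/\xi}$, it also follows that
$$\tilde\psi(f_n)/Z_0=\lambda_0^n\,\big(g_n+O(\delta)\big).$$

Insert this and Lemma 4.1 into (12). Since $g_{n-1}=g_n+O(\delta)$ and $\lambda_0^ng_n\le n\lambda_0^n/\xi=O(\delta)$, we obtain for $n\ge2$
$$\Delta(v_n)=\frac{\kappa\,c_0\,(\lambda_0^{-1}-\lambda_0)}{S}\;g_n+O(\delta).\tag{13}$$

To identify the constant, note that $\rho(z_0)=0$ makes $(\phi_1,\phi_2)$ proportional to $(CX-1,\,X-C)$ at $z_0$. Therefore
$$N\cdot(X-X^{-1})=S^2(\phi_1+X\phi_2)$$
at $z_0$. Differentiating $\rho(z_0)=0$ with respect to $h$ gives $ds_0/dh=2S(\phi_1+X\phi_2)/\rho'(z_0)$. Since $c_0=2N(z_0)/\rho'(z_0)$, the constant in (13) equals
$$\kappa\,\frac{ds_0}{dh}=-\frac{d}{dh}\log\lambda(\alpha)=\Delta_\infty .$$
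It is positive by (1) and Lemma 2.1.

Finally, the error term in (13) is uniform in $n$. So for one sufficiently large fixed $n$, we have $\Delta(v_n)\asymp\delta$. By Lemma 3.1, the same holds at every fixed vertex. This also covers the cases $n=0,1$ of the formula. ∎

## 6. Conclusion and further questions

We located the filling transition by comparing two singularities of the glued function. One is the point $z_0$, which belongs to a single wall. The other is the pole in (7), which belongs to the bulk. Their distance is $\delta$. We did not need to solve the functional equations explicitly.

Our observables give the magnetisation only on the walls, whereas the law predicted in [18, 19] concerns the height of the interface above the apex.

**Question 1.** Does $\Delta(v)$ have the corresponding exponential limit at interior points at distance of order $\xi$ from the apex?

Our sides follow lattice directions. A general periodic staircase would replace $\rho$ by a matrix.

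**Question 2.** Does Theorem 1.1 hold for sides of arbitrary slope?

When $\delta>0$, we have only shown that the two extreme Gibbs measures differ.

**Question 3.** What are all the extremal Gibbs measures of a re-entrant wedge?

## Appendix A. Verification of the linear relations

*Proof of Lemma 3.3.* In finite volume, $\langle\mu_\gamma\rangle$ is a ratio of partition functions, with the couplings on $\gamma$ negated in the numerator. The high temperature expansion shows that it is at most $1$. Since $\mu_\gamma>0$, we get $|\Phi|\le1$.

We use two facts. The first is $e^{-2J\sigma_u\sigma_v}=\cosh2J-\sigma_u\sigma_v\sinh2J$. The second is that reversing the spins in a finite set $A$ replaces $\gamma$ by $\gamma\triangle\partial A$, where $\partial A$ is the set of edges and spokes leaving $A$.

Fix $d=(u^*,f^*)$. Let $\Phi_0(c)$ be the expectation defining $\Phi(c,d)$, taken without the sign coming from the order, so that $\Phi_0(d)=1$.

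Suppose $uv$ has type 1. If $uv\notin\gamma(f^*)$, the first fact shows that $\Phi_0$ satisfies (6). Otherwise it satisfies (6) with $\sinh2J$ negated. This is repaired by changing the sign of $\Phi_0$ on one pair of partners.

Suppose $uv$ has type 2. Let $A$ be the set of vertices on the level of $u$, from ray $0$ up to and including $u$. Then $v\notin A$, the edge $uv$ lies in no string, and
$$\gamma(f^+)=\gamma(f^-)\triangle\{uv\}\triangle\partial A .$$
If $u^*\notin A$, the two facts show that $\Phi_0$ satisfies (6) with $\varepsilon=-1$. Otherwise both values at $f^+$ acquire an extra sign. This is again repaired by changing the sign on one pair of partners.

In both cases, partners are consecutive in the order $\prec$. Consider the interval between the two pairs, including the nearer member of each. For type 1 it consists of the corners whose string contains $uv$. For type 2 it consists of the corners whose vertex lies in $A$. So a repair is needed exactly when $d$ lies in this interval. The signs in the definition of $\Phi$, with the stated diagonal convention, make exactly this repair. ∎

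*Proof of Lemma 3.4.* Every corner at a vertex of the wedge belongs to one or two radial edges. In the second case the two definitions of $\arg$ agree, because $\omega_{j-1}+\theta_{j-1}=\omega_j-\theta_j$. At a radial edge, (6) is given by (2) and (3), since $\cosh2J_e=\operatorname{nc}\theta_e$.

Now let $u=(p+1,q)$ and $v=(p,q+1)$ in sector $j$. Put $\tau=\pi/2-\theta_{j-1}-\theta_j$ and $\omega=\omega_{j-1}-\theta_{j-1}-\tau$. The definition of $\arg$ gives
$$\arg(v,f^\mp)=\omega\mp\tau,\qquad \arg(u,f^-)=\omega-\pi+\tau,\qquad \arg(u,f^+)=(\omega-\pi-\tau)+2\pi .$$
Moreover $X_{j-1}(z)/X_j(z)=x_\tau(z-\omega)$, because $\epsilon(z+\pi)=1/\epsilon(z)$.

So the four values of $e_z$ are those of a radial edge from $v$ to $u$ with direction $\omega$ and angle $\tau$, except that the value at $(u,f^+)$ has the opposite sign. Hence (2) and (3) give (6) with $\varepsilon=-1$. ∎

## References

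1. D. B. Abraham. Solvable model with a roughening transition for a planar Ising ferromagnet. *Phys. Rev. Lett.* 44 (1980).
2. D. B. Abraham and A. Maciołek. Filling transition: exact results for Ising corners. *Phys. Rev. Lett.* 89 (2002).
3. R. J. Baxter. *Exactly Solved Models in Statistical Mechanics*. Academic Press, 1982.
4. C. Boutillier, B. de Tilière and K. Raschel. The Z-invariant massive Laplacian on isoradial graphs. *Invent. Math.* 208 (2017).
5. C. Boutillier, B. de Tilière and K. Raschel. The Z-invariant Ising model via dimers. *Probab. Theory Related Fields* 174 (2019).
6. D. Chelkak, D. Cimasoni and A. Kassel. Revisiting the combinatorics of the 2D Ising model. *Ann. Inst. Henri Poincaré D* 4 (2017).
7. D. Chelkak, C. Hongler and R. Mahfouf. Magnetization in the zig-zag layered Ising model and orthogonal polynomials. arXiv:1904.09168.
8. D. Chelkak, K. Izyurov and R. Mahfouf. Universality of spin correlations in the Ising model on isoradial graphs. *Ann. Probab.* 51 (2023).
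9. P. Concus and R. Finn. On the behavior of a capillary surface in a wedge. *Proc. Natl. Acad. Sci. USA* 63 (1969).
10. G. Delfino and A. Squarcini. Phase separation in a wedge: exact results. *Phys. Rev. Lett.* 113 (2014).
11. A. Elvey Price. Enumeration of three quadrant walks with small steps and walks on other M-quadrant cones. arXiv:2204.06847.
12. S. Friedli and Y. Velenik. *Statistical Mechanics of Lattice Systems*. Cambridge University Press, 2017.
13. J. Fröhlich and C.-E. Pfister. Semi-infinite Ising model II. The wetting and layering transitions. *Comm. Math. Phys.* 112 (1987).
14. J. Groeneveld, R. J. Boel and P. W. Kasteleyn. Correlation-function identities for general planar Ising systems. *Physica A* 93 (1978).
15. E. H. Hauge. Macroscopic theory of wetting in a wedge. *Phys. Rev. A* 46 (1992).
16. L. P. Kadanoff and H. Ceva. Determination of an operator algebra for the two-dimensional Ising model. *Phys. Rev. B* 3 (1971).
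17. J. L. Lebowitz. GHS and other inequalities. *Comm. Math. Phys.* 35 (1974).
18. A. O. Parry, M. J. Greenall and A. J. Wood. Wedge covariance for two-dimensional filling and wetting. *J. Phys.: Condens. Matter* 14 (2002).
19. A. O. Parry, C. Rascón and A. J. Wood. Universality for 2D wedge wetting. *Phys. Rev. Lett.* 83 (1999).
20. C.-E. Pfister and Y. Velenik. Interface, surface tension and reentrant pinning transition in the 2D Ising model. *Comm. Math. Phys.* 204 (1999).
21. M. Pleimling. Critical phenomena at perfect and non-perfect surfaces. *J. Phys. A* 37 (2004).
22. S. Smirnov. Conformal invariance in random cluster models I. *Ann. of Math.* 172 (2010).
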